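# Unique Continuation and Global Uniqueness in Three-Dimensional Anisotropic Elastodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of the density and all 21 stiffness coefficients of a smooth elastic body from its dynamic response on an arbitrary boundary patch. Suppose that, outside a closed set of zero area, the determinant of the acoustic matrix defines a nonsingular complex plane curve. We prove that if the medium has the unique continuation property, then no other smooth medium has the same response. In particular, every real-analytic medium of this kind is determined among all smooth media. Nothing is assumed about the second medium or about the rays. For an open dense set of smooth media, with no continuation hypothesis, we show that nonuniqueness forces unique continuation to fail along the whole outer boundary of the region where the media differ. The proof localizes the kernel of an operator intertwining the two wave equations. It uses a Carleman estimate with a complex parameter, a blow-up of the support of the kernel, and a quadratic estimate based on rigid motions.

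## 1. Introduction

### 1.1. Elastic systems and inverse boundary problems

Let $\Omega\subset\mathbb R^3$ be a bounded connected domain with smooth boundary, and let $\Gamma\subset\partial\Omega$ be nonempty and open. A *medium* is a pair $(\rho,C)$, smooth on $\overline\Omega$, with $\rho>0$ and $C_{ijkl}=C_{jikl}=C_{klij}$ positive definite on symmetric matrices. Consider

$$\rho\,\partial_t^2u=\operatorname{div}(C\nabla u),\qquad (C\nabla u)\nu|_{\partial\Omega}=f,\qquad u=0\ \text{ for }t\le0. \tag{1.1}$$

The response $\Lambda$ maps a smooth traction $f$ supported in $(0,\infty)\times\Gamma$ to $u|_{(0,\infty)\times\Gamma}$. The inverse problem is to determine $(\rho,C)$ from $\Lambda$.

Define the acoustic matrix and the characteristic polynomial by

$$A(x,\xi)_{ik}=\rho^{-1}C_{ijkl}\xi_j\xi_l,\qquad F(\omega,\xi)=\det(\omega^2I-A(\xi)).$$

A tensor is *nonsingular* if the sextic $\{\det A(\zeta)=0\}\subset\mathbb{CP}^2$ is nonsingular. It is *regular* if, in addition, zero is an algebraically simple eigenvalue of $A(\zeta)$ at each point of this curve with a real tangent line. Both conditions are open. A real covector $p\ne0$ is *Stroh-simple* if $\mu\mapsto\det A(\xi+\mu p)$ has simple roots for every real $\xi$ not parallel to $p$. For a nonsingular tensor the other directions lie on finitely many great circles.

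A covector $N=(\sigma,p)\neq0$ at $(t,x)$ is a *support conormal* if there are a local $H^2$ solution $u$ of the wave equation and a $C^2$ function $\Psi$ such that $\Psi|_{\operatorname{supp}u}$ has a local maximum at $(t,x)$ and $d\Psi(t,x)=N$. The medium has the *unique continuation property* if every point has a neighborhood and a constant $c>0$ such that no support conormal over that neighborhood satisfies $|\sigma|<c|p|$.

### 1.2. Uniqueness theorems

Below, $Z\subset\overline\Omega$ is a closed set of two-dimensional Hausdorff measure zero, possibly empty.

**Theorem 1.1.** *Suppose that $(\rho_1,C_1)$ is nonsingular outside $Z$ and extends to a neighborhood of $\overline\Omega$ as a smooth medium with the unique continuation property. If $(\rho_2,C_2)$ is any medium with $\Lambda_2=\Lambda_1$, then $\rho_2=\rho_1$ and $C_2=C_1$ on $\overline\Omega$.*

By Holmgren's theorem [9, Theorem 8.6.5], an analytic system has no noncharacteristic support conormal. This gives the following.

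**Corollary 1.2.** *A medium that is real-analytic on $\overline\Omega$ and nonsingular outside $Z$ is determined by $\Lambda$ among all smooth media.*

The second theorem has no continuation hypothesis.

**Theorem 1.3.** *Let $(\rho_1,C_1)$ be regular outside $Z$. Suppose that $\Lambda_1=\Lambda_2$ and that the two media coincide near a point of $\Gamma$. Let $O\subset\Omega$ be the component, adjacent to that point, of the interior of the set where they coincide.*

*Let $x_0\in(\Omega\cap\partial O)\setminus Z$, and suppose that near $x_0$ the set $O$ contains one side of a smooth surface through $x_0$ with normal $\nu$. Then the first medium has support conormals $(0,p_k)$ over points $x_k$, with $x_k\to x_0$ and $p_k\to\nu$. In particular, $\nu$ is not Stroh-simple.*

Points admitting such a surface are dense in $\Omega\cap\partial O$. The hypothesis on the first medium holds on an open dense set of smooth media (Proposition 2.2).

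**Corollary 1.4.** *Let $(\rho_1,C_1)$ be regular on $\overline\Omega$. There is $\varepsilon>0$ such that every nonzero smooth perturbation supported in a closed ball of radius $\varepsilon$ in $\Omega$ changes the response on every patch $\Gamma$.*

These results do not settle the problem for all smooth media. They leave open the media in which unique continuation fails along an entire enclosing surface. They also exclude a first medium that is isotropic or transversely isotropic on an open set, since those tensors are singular. The second medium is unrestricted.

### 1.3. Related work

For isotropic media, static uniqueness was proved in [14] and [6]. Diao, Dong, Durdiev and Zhou [7] proved uniqueness at a fixed frequency and in finite time. Their dynamical argument uses boundary control [1] and unique continuation for the Lamé system [8]. Earlier recovery of the wave speeds required a convex foliation [17].

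For anisotropic media, the interior results known to us restrict both unknown media. They treat piecewise homogeneous media [3], piecewise analytic media with prescribed symmetry [4], or certain transversely isotropic parameters under convexity conditions [5]. Anisotropic perturbations of an isotropic background are studied in [12]. Ilmavirta, Salo, Schlüter and Windisch [11] determine boundary values for generic pairs and record generic interior uniqueness as a conjecture. Theorem 1.1 reduces interior uniqueness to unique continuation for one of the two media. Unique continuation can fail for smooth elliptic equations of higher order [15], so we do not take it for granted in Theorem 1.3.

Several ideas below come from earlier work. The intertwining operator is the basic object of the boundary control method [1]. Theorem 4.1 adapts the arguments of Tataru [18], Hörmander [10] and Robbiano and Zuily [16]. Gaining two powers of a radius from exactly reproduced functions is a central step in the solution of the anisotropic Calderón problem [13, 2], where harmonic coordinates play the role that rigid motions play here.

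### 1.4. Main analytical challenges

First, the slowness surface has complex multiple points, which obstruct the usual Carleman estimates. Rotating the Carleman parameter in the complex plane avoids them, except for a one-dimensional set of conormal directions.

Second, there are three wave speeds, so domains of influence do not isolate points. The intertwining operator could match different modes of the two media and spread over a sector. We exclude this by following the modes through the glancing directions.

Third, even without such a sector the three modes could be displaced differently. An estimate that is quadratic in the displacement excludes this.

### 1.5. The proof strategy

Let $O$ be a region where the media agree. The data give an operator $U$ that intertwines the two wave equations and is the identity on $O$. Near a boundary point of $O$, let $w$ be the distance by which its kernel spreads from the diagonal, and let $d$ be the size of $A_2-A_1$. A blow-up shows that $w$ is small compared with the depth. A barrier then bounds $w$ linearly by $d$, while the rigid motions bound $d$ superlinearly by $w$. Hence both vanish, and $O$ can be enlarged.

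### 1.6. Conventions

Dot products of complex vectors are bilinear, and $D=-i\partial$. For real $\xi$, the eigenvalues of $A(\xi)$ are $\lambda_1^2\le\lambda_2^2\le\lambda_3^2$ with $\lambda_a\ge0$. The function $\lambda_3$ is a norm. An *acoustic axis* is a real direction with a multiple eigenvalue. The *slowness surface* is $S=\{F=0\}\subset\mathbb{CP}^3$. It has no real point with $\omega=0$, so it contains no real line. The matrix $A$ determines $C/\rho$. In estimates, $c$ and $C$ denote positive constants.

### 1.7. Organization of the paper

Section 2 contains the algebra, Section 3 the boundary determination, and Section 4 the continuation theorems. Sections 5–7 prove local rigidity. Section 8 completes the proofs.

## 2. The slowness surface

This section concerns a single tensor. We derive the consequences of nonsingularity and describe the covectors for which a Carleman estimate is available.

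### 2.1. Nonsingular tensors

**Lemma 2.1.** *Let the tensor be nonsingular.*

1. *$S$ has finitely many singular points, and there are finitely many acoustic axes.*
2. *The restriction of $F$ to any real projective plane is square-free.*
3. *The polynomial $\det(\lambda I-A(\xi))$ is irreducible. If a matrix $Y(\xi)$ is linear in $\xi$, commutes with $A(\xi)$, and satisfies $Y(\xi)\eta=Y(\eta)\xi$, then $Y=0$.*

*Proof.* (1) A singular curve of $S$ would meet $\{\omega=0\}$ at a singular point of the sextic. At an acoustic axis the matrix $\lambda_a^2I-A$ has corank at least two for some $a$, which gives a singular point of $S$.

(2) This holds for the plane $\{\omega=0\}$. In another plane $\Pi$, a repeated component would contain a point $(0,\zeta)$, and $\Pi$ would be tangent to $S$ there. Since $\partial_\omega F(0,\zeta)=0$, the plane contains $(1,0)$. As $F(1,0)\neq0$, the repeated factor has positive degree in $\omega$. Every real $\xi$ with $(0,\xi)\in\Pi$ is then an acoustic axis, contrary to (1).

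(3) By (1), the hypersurface $\det(\lambda I-A(\xi))=0$ in $\mathbb C^4$ has a singular set of dimension at most one. It is therefore normal by Serre's criterion, and irreducible since it is connected. The matrix $A(\xi)$ generically has simple spectrum, so $Y=\alpha_0+\alpha_1A+\alpha_2A^2$ with rational functions $\alpha_k(\xi)$ homogeneous of degree $1-2k$. By the Cayley–Hamilton theorem for $Y$, the function $\alpha_0+\alpha_1\lambda+\alpha_2\lambda^2$ is integral over $\mathbb C[\xi]$. Normality makes each $\alpha_k$ a polynomial. Thus $Y=\alpha_0(\xi)I$, and $\alpha_0(\xi)\eta=\alpha_0(\eta)\xi$ gives $\alpha_0=0$. ∎

**Proposition 2.2.** *The irregular tensors form a closed semialgebraic set of codimension at least two. Hence the media in an open dense subset of all smooth media are regular outside a closed set of zero area. Nonsingular tensors are also open and dense in each symmetry class containing the cubic tensors.*

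*Proof.* Let $\zeta$ be an offending point of the sextic. It is not real.

Suppose first that $\ker A(\zeta)=\mathbb Ca$. Put $e=\operatorname{sym}(\zeta\otimes a)$ and $\tau=Ce$. Then $\tau\zeta=0$, and $\nabla\det A(\zeta)$ is a nonzero multiple of $\tau a$. Since $\tau:e=0$, positivity makes $\operatorname{Re}e$ and $\operatorname{Im}e$ independent. The map $C\mapsto Ce$ then has range $\{\tau:\ \tau:\bar e\in\mathbb R\}$, and $\tau:\bar e>0$ for positive $C$. So $m$ independent complex linear conditions on $\tau$ impose $2m$ real conditions on $C$. There are three cases.

- If $a\parallel\zeta$, then $\tau\zeta=0$ gives 6 real conditions, with 4 parameters.
- If $a\not\parallel\zeta$ and the curve is singular at $\zeta$, then $\tau\zeta=\tau a=0$ gives 10 conditions, with 8 parameters.
- If $a\not\parallel\zeta$, the tangent is real and the eigenvalue is not simple, then $a\cdot a=0$. The equations $\tau\zeta=0$, $\bar\zeta\cdot\tau a=0$ give 8 conditions, with 6 parameters.

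If instead $\operatorname{rank}A(\zeta)\le1$, use that $C\mapsto A(\zeta)$ maps onto the symmetric matrices with $\bar\zeta\cdot A\bar\zeta$ real. The rank condition gives 6 conditions, with 4 parameters. The codimension is at least two in every case. The assertion on media follows by transversality to a Whitney stratification.

For a cubic tensor, normalize $A=\alpha(\zeta\cdot\zeta)I+\beta\zeta\zeta^T+\operatorname{diag}(\zeta_i^2)$. Then

$$\det A=\alpha^2(\alpha+\beta+1)e_1^3+\alpha(2\beta+1)e_1e_2+(3\beta+1)e_3,$$

where $e_k$ are the elementary symmetric functions of the $\zeta_i^2$. These curves are Zariski dense in the net spanned by $e_1^3,e_1e_2,e_3$, which contains the Fermat sextic. Nonsingularity is Zariski open, so the last assertion follows. ∎

### 2.2. Admissible covectors

A real covector $N=(\sigma,p)$ is *admissible* if there is $\tau\in\mathbb R$ such that $\tau+i$ is not a multiple root of

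$$\mu\longmapsto F\big((0,\xi)+\mu N\big) \tag{2.1}$$

for any $\xi\in\mathbb R^3$. Taking $\xi=0$ shows that this requires $F(N)\ne0$. Let $\mathcal B$ be the set of inadmissible covectors, including zero.

The set $\mathcal B$ is a cone, invariant under separate sign changes of $\sigma$ and $p$. Ellipticity of $A$ bounds the relevant $\xi$, so inadmissibility is a closed condition on the tensor and $N$ jointly. The covector $(1,0)$ is admissible, so $|\sigma|\le C|p|$ on $\mathcal B$. Finally, $(0,p)$ is admissible exactly when $p$ is Stroh-simple.

**Lemma 2.3.** *For a nonsingular tensor there is a semialgebraic set $\mathcal E\subset\mathbb{RP}^3$ of dimension at most one such that $\mathcal B\setminus\{0\}\subset\{F=0\}\cup\mathcal E$.*

*Proof.* Call a real line *bad* if $F$ has a non-real multiple root on it. A real plane contains finitely many bad lines. Indeed, each is a bitangent of the reduced plane section or joins a non-real singular point to its conjugate. Every line lies in a one-parameter family of planes, so the bad lines form a set of dimension at most two.

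Let $\mathcal E_0$ be the set of points on infinitely many bad lines, and suppose it contains a smooth semialgebraic surface. The pairs consisting of a point of this surface and a bad line through it form a set of dimension at least three. The pairs for which the line does not lie in the surface near the point have dimension at most two. Hence infinitely many bad lines are tangent to the surface at some point. They lie in one plane, a contradiction.

Let $\mathcal E$ be the union of $\mathcal E_0$ and the bad lines in $\{\omega=0\}$. If $N\notin\mathcal E$ and $\sigma=0$, then $p$ is Stroh-simple. If $N\notin\mathcal E$ and $\sigma\ne0$, each bad line through $N$ determines $\xi$ up to a real factor. The non-real multiple roots of (2.1) with $\xi\neq0$ therefore have finitely many arguments, and we choose $\tau+i$ to avoid them. When $F(N)\ne0$ this choice also works for $\xi=0$. ∎

**Lemma 2.4.** *Fix a nonsingular tensor. For $\eta_0$ in an open dense set, the $\lambda_a(\eta_0)$ are distinct and the following holds. For all nearby tensors and all $\eta$ near $\eta_0$, the inclusion $(\sigma,\eta)\in\mathcal B$ implies $\sigma=\pm\lambda_a(\eta)$ for some $a$.*

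*Proof.* The smooth real points of $S$ at which some real line has intersection multiplicity at least four are nowhere dense. Otherwise, on an open graph $z=u(x,y)$ in $S$ there is a smooth field $X\ne0$ with $u''(X,X)=u'''(X,X,X)=0$. Differentiation gives $u''(\nabla_XX,X)=0$. Where $u''$ is nondegenerate, the integral curves of $X$ are straight and $u$ is affine along them. If $u''$ is degenerate on an open set, the graph is developable. In both cases $S$ contains a real line, which is impossible.

Choose $\eta_0$ off the acoustic axes so that no $(\sigma,\eta_0)$ belongs to $\mathcal E$ and no $(\pm\lambda_a(\eta_0),\eta_0)$ is such a point. If the assertion fails, there are noncharacteristic inadmissible $N_k$, for tensors converging to the given one, with $N_k\to N_0=(\pm\lambda_a(\eta_0),\eta_0)$. Choose $\mu=\tau+i$ that is not a multiple root for $N_0$ and any $\xi\ne0$, as in Lemma 2.3. It is a multiple root for $N_k$ and some $\xi_k\ne0$, and necessarily $\xi_k\to0$. The real polynomials $m\mapsto F_k(N_k+m(0,\xi_k/|\xi_k|))$ have double roots at $|\xi_k|/\mu$ and at its conjugate. In the limit, a real line meets $S$ at $N_0$ with multiplicity at least four, a contradiction. ∎

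**Lemma 2.5.** *Near a regular tensor there is $c>0$ such that every $(\sigma,p)$ with $0<|\sigma|<c|p|$ is admissible.*

*Proof.* Otherwise there are tensors converging to the given one and inadmissible $(\sigma_k,p_k)$ with $0\ne\sigma_k\to0$, $|p_k|=1$ and $p_k\to p$. For each $\tau\in[0,1]$, the number $\mu=\tau+i$ is a multiple root of (2.1) at a point $(\sigma_k\mu,\zeta)$, where $\zeta=\xi(\tau)+ip_k$ and $\xi(\tau)$ is real and bounded. By semialgebraic choice and uniform cell decomposition, we may take $\xi(\tau)$ to be $C^1$, with monotone components, on an interval $J_k$ of length bounded below.

Every limit $\zeta_0$ of these points lies on the sextic, has imaginary part $p$, and has a real tangent line through $p$. There are finitely many such points. Along a subsequence, therefore, $\zeta\to\zeta_0$ uniformly and $\int_{J_k}|\xi'|\,d\tau\to0$.

By regularity, $A_k$ has a simple holomorphic eigenvalue $\kappa_k$ near $\zeta_0$ that tends to zero there, and its gradient has a nonzero limit. The multiple-root equations are

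$$\kappa_k(\zeta)=\sigma_k^2\mu^2,\qquad p_k\cdot\nabla\kappa_k(\zeta)=2\sigma_k^2\mu.$$

Together with Euler's identity they give $\nabla\kappa_k=\gamma X+O(\sigma_k^2)$. Here $X$ is a real unit normal to $p_k$ and $\xi(\tau)$, and $\gamma\to\gamma_0\ne0$. Differentiating the first equation gives

$$2\sigma_k^2\mu=\gamma\,X\cdot\xi'+O(\sigma_k^2|\xi'|).$$

Thus $|\operatorname{Im}(\mu/\gamma)|\le C|\xi'|$. After integration, $\operatorname{Im}((\tau+i)/\gamma_0)$ vanishes on an interval, which is impossible. ∎

## 3. Boundary determination and a common exterior extension

We first recover the boundary values without any condition on the second tensor. This lets us replace the boundary data by interior data in an attached cap.

**Proposition 3.1.** *If $\Lambda_1=\Lambda_2$, the media agree at every point of $\Gamma$ where the first is nonsingular.*

*Proof.* Dilate time and space about the point. By the energy estimate, the responses converge to those of two homogeneous half-spaces $x_3>0$, which therefore agree. Take the Laplace transform in $t$, with parameter $s>0$, and the tangential Fourier transform, with variable $\xi\perp e_3$. Write

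$$\rho_jA_j(\xi+\mu e_3)=T_j\mu^2+(R_j+R_j^T)\mu+Q_j,\qquad (R_j)_{ik}=(C_j)_{i\alpha k3}\xi_\alpha .$$

The displacement $a$ and the traction $b=(R_j^T+\mu T_j)a$ of a mode $e^{i\mu x_3}a$ form an eigenvector, with eigenvalue $\mu$, of the Stroh matrix

$$\mathcal N_j=\begin{pmatrix}-T_j^{-1}R_j^T&T_j^{-1}\\ R_jT_j^{-1}R_j^T-Q_j-\rho_js^2&-R_jT_j^{-1}\end{pmatrix}.$$

The two matrices have the same spectral subspace $\mathcal G$ for $\operatorname{Im}\mu>0$, since it is the graph of the transformed response. At $\xi=0$ it is $\{b=is(\rho_jT_j)^{1/2}a\}$. Hence $\rho_1T_1=\rho_2T_2=:B$, and

$$\mathcal Y(\xi)=\frac{\mathcal N_1}{\rho_1}-\frac{\mathcal N_2}{\rho_2}=\begin{pmatrix}-Y(\xi)&0\\ *&*\end{pmatrix},\qquad Y(\xi)=B^{-1}(R_1-R_2)^T.$$

This matrix is independent of $s$ and preserves $\mathcal G$.

Continue analytically in $(s^2,\xi)$. Then $\mathcal Y$ preserves the span of each triple of eigenlines of $\mathcal N_1$ in the monodromy orbit of the decaying triple. The monodromy is transitive by Lemma 2.1(3). The minimal nonempty intersections of these triples therefore have a common size and partition each triple. That size is one or three.

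Take a real $\xi$ such that the line $\xi+\mathbb Re_3$ contains no acoustic axis, and let $\omega_*$ be the minimum of $\lambda_3$ on it. At $s^2=-\omega_*^2$ there are four simple real roots and one double root. A small loop about this value exchanges one decaying root with one growing root and fixes the others. So two triples meet in exactly two elements, and the common size is one.

Thus $\mathcal Y$ preserves each eigenline of $\mathcal N_1$. It follows that $Y(\xi)$ commutes with $A_1(\xi+\mu e_3)$. Extend $Y$ to $\eta\in\mathbb R^3$ by

$$(BY(\eta)\eta')_k=(C_1-C_2)_{ijk3}\,\eta'_i\eta_j .$$

This expression is symmetric in $\eta,\eta'$, and $Y(e_3)=(\rho_1^{-1}-\rho_2^{-1})I$. Lemma 2.1(3) gives $Y=0$, so $\rho$, $T$ and $R$ agree. Now $\mathcal Y(a,b)=(0,\rho_1^{-1}(Q_2-Q_1)a)$. Since $\mathcal G$ is a graph over $a$, we get $Q_1=Q_2$. ∎

Push a small disc in $\Gamma\setminus Z$ outward to obtain a smooth domain $\Omega_e\supset\Omega$ with connected cap $E=\Omega_e\setminus\overline\Omega$. On $E$, give both media the values of the extension of the first. By Proposition 3.1 the second extended medium is Lipschitz.

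Let $L_j=-\rho_j^{-1}\operatorname{div}C_j\nabla$ be the traction-free self-adjoint operator in $\mathcal H_j=L^2(\Omega_e,\rho_j\,dx)$, and put $W_j(t)=\cos(t\sqrt{L_j})$. These waves have finite speed. We have $C_c^\infty\subset D(L_j)\subset H^2_{\rm loc}$, and $\ker L_j$ contains the rigid motions $r(x)=a+b\times x$.

**Lemma 3.2.** *For $f\in C_c^\infty(E)$ and all $t$, $W_1(t)f=W_2(t)f$ on $E$.*

*Proof.* Let $u_1$ be the causal solution in the first medium with source $\theta(t)f$, where $\theta\in C_c^\infty(0,\infty)$. Its weak traction on $\partial\Omega$ is supported in a compact subset of $\Gamma$. By density, the equality $\Lambda_1=\Lambda_2$ extends to such tractions. Replace $u_1$ in $\Omega$ by the solution for the second medium with the same traction. The traces on $\Gamma$ agree, so the result is the causal solution for the second medium in $\Omega_e$. The two solutions thus agree on $E$. Duhamel's formula, with $\theta$ arbitrary, gives the assertion. ∎

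## 4. Unique continuation with a complex parameter

Write $\mathcal B(x)$ for the inadmissible cone of the tensor at $x$.

**Theorem 4.1.** *For Lipschitz coefficients, every support conormal over $x$ belongs to $\mathcal B(x)$.*

*Proof.* Put $X=(t,x)$. Suppose that $N$ is admissible at the origin, with $\mu=\tau+i$, and that $N\cdot X\le K'|X|^2$ on $\operatorname{supp}u$ near zero. We show that $u$ vanishes near zero. Set

$$\psi=N\cdot X+\tfrac M2(N\cdot X)^2-K|X|^2,\qquad K=1+\tfrac32K',\qquad H=\psi'',\qquad z=1-i\tau .$$

On $\operatorname{supp}u$, in a ball depending on $M$, we have $\psi\le-|X|^2$. Let $a$ be the first column of $H$, and put $\epsilon=(1+|\mu||a|)^{-2}$ and $G=\exp(-\epsilon hD_t^2/2)$. Since $Gt=(t+i\epsilon hD_t)G$,

$$Ge^{z\psi/h}\,hD=\mathcal D\,Ge^{z\psi/h},\qquad \mathcal D=hD+\mu\,(N+HX+i\epsilon a\,hD_t).$$

The components of $\mathcal D$ commute with one another, and

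$$[\mathcal D_k^*,\mathcal D_j]=2h\big(MN_jN_k-2K\delta_{jk}-\epsilon|\mu|^2a_ja_k\big). \tag{4.1}$$

Write $\|v\|_k=\|\langle hD\rangle^kv\|$ and $P(x,\zeta)=\zeta_0^2I-A(x,\zeta')$. Constants without a subscript are independent of $M$, and $h$ is small depending on $M$.

*Constant coefficients.* Freeze $P$ at a point near zero, and set $Q=\langle hD\rangle^{-4}F(\mathcal D)$. Let $v$ be supported in $|X|\le\delta$, with $\delta M$ small. The adjugate identity gives $\|Qv\|\le C\|P(\mathcal D)v\|$.

Let $\Xi$ be the dual variable and $b$ the principal symbol of $h^{-1}[Q^*,Q]$. On $\{X=0,\ \Xi_0=0,\ Q=0\}$, the variable $\Xi$ is bounded and admissibility gives $|N\cdot\nabla F|\ge c$. By (4.1), $b\ge2cM\langle\Xi\rangle^4$ there for large $M$, after decreasing $c$. Moreover $Q$ is elliptic when $|\Xi|$ is large and $|\Xi_0|\ll|\Xi|$. Hence there are $\gamma,\delta>0$, depending on $M$, such that

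$$b+\gamma|Q|^2+\gamma\,\Xi_0^2\langle\Xi\rangle^2\ge cM\langle\Xi\rangle^4\qquad(|X|\le\delta).$$

Since $2\|Qv\|^2\ge\langle[Q^*,Q]v,v\rangle+\gamma h\|Qv\|^2$, Gårding's inequality yields

$$Mh\|v\|_2^2\le C\|P(\mathcal D)v\|^2+C_Mh\|hD_tv\|_1^2, \tag{4.2}$$

uniformly in the freezing point.

*Lipschitz coefficients.* Take a partition $\sum\theta_j(x)^2=1$ at scale $\sqrt h$. Apply (4.2) to $\theta_jv$, freezing the coefficients on its support. The freezing errors, the commutators and the bounded first-order terms contribute at most $Ch\|v\|_2^2$ in total. Fix $M$ large enough to absorb them. Then (4.2) holds for the full conjugated operator.

*Decay on a ray.* Let $u_0=\chi u$, where $\chi=1$ near zero and $\operatorname{supp}\chi\subset\{|X|<\delta/3\}$, and set $v=Ge^{z\psi/h}u_0$. The norm $\|e^{z\psi/h}u_0\|_2$ is bounded. By the Gaussian decay of the kernel of $G$, cutting $v$ off to $|X|\le\delta$ produces errors $O(e^{-c/h})$.

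The commutator of the wave operator with $\chi$, applied to $u$, is supported where $\psi\le-c$. For each $\kappa>0$, the Gaussian multiplier also gives $\|hD_tv\|_1\le\kappa\|v\|_1+O(e^{-c_\kappa/h})$. Taking $\kappa$ small in (4.2), we obtain $\|v\|=O(e^{-c/h})$.

*Conclusion.* Let $\varphi$ be a Schwartz field with compactly supported Fourier transform, and put $\Phi(\zeta)=\int e^{\zeta\psi}u_0\cdot\varphi\,dX$. The fields $G^{-1}\varphi$ are uniformly bounded, so $\Phi(z/h)=O(e^{-c/h})$. Thus $e^{c\zeta}\Phi(\zeta)$ is bounded on the ray through $z$ and on the imaginary axis. By the Phragmén–Lindelöf theorem in the two resulting sectors, it is bounded for $\operatorname{Re}\zeta\ge0$.

The pushforward of $u_0\cdot\varphi\,dX$ by $\psi$ is therefore supported in $(-\infty,-c]$. The fields $\varphi$ are dense, so $u_0=0$ where $\psi>-c$. ∎

Waves starting from rest can be continued without any information on stationary conormals.

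**Lemma 4.2.** *Let $O$ be connected and open. Suppose that, locally in $O$, there is $c>0$ such that no support conormal has $0<|\sigma|<c|p|$. If an $H^2_{\rm loc}$ solution on $\mathbb R\times O$ vanishes for $t<0$ and on $\mathbb R\times O'$, with $O'$ nonempty and open, then it vanishes identically.*

*Proof.* Let $(t_1,x_1)\in\operatorname{supp}u$ and $|x_2-x_1|<r$, where $r$ is small and locally uniform. Choose a smooth function $\chi$ with $\chi(0)=0$, $\chi'>1/c$ and $\chi(2r)>t_1+\chi(r)$. Minimize $t+\chi(|x-x_2|)$ over the points of $\operatorname{supp}u$ with $|x-x_2|\le2r$. Since $t\ge0$ there, the minimum exists and has $|x-x_2|<2r$. If $x\ne x_2$, it gives a forbidden conormal. Hence $x_2$ lies in the spatial projection of the support. This projection is therefore open and closed in $O$, and so it is empty. ∎

## 5. The intertwining operator

Assume the hypotheses of Theorem 1.1 or Theorem 1.3. From now on, $O\subset\Omega_e$ is the component containing $E$ of the interior of the set where the media agree.

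### 5.1. Construction

**Lemma 5.1.** *There is a partial isometry $U:\mathcal H_1\to\mathcal H_2$ with $UW_1(t)=W_2(t)U$ and $U=U^*=I$ on $L^2(O)$. Its initial space is the closed span of the waves $W_1(t)f$ with $f\in L^2(O)$. For $g$ in this space and every rigid motion $r$, we have $(Ug,r)_{\mathcal H_2}=(g,r)_{\mathcal H_1}$.*

*Proof.* The set $O\setminus Z$ is connected and dense in $O$. Lemma 4.2 applies there, either by the unique continuation property or by Lemma 2.5 and Theorem 4.1.

For $f\in C_c^\infty(O)$, the difference $(W_1(t)-W_2(t))f$ solves the common equation in $O$ with zero initial data. Extend it by zero to $t<0$. If $f$ is supported in $E$, it vanishes on $E$ by Lemma 3.2, hence on $O$. By self-adjointness it then vanishes on $E$ for every $f\in C_c^\infty(O)$, hence again on $O$.

The identity $2W_j(t)W_j(s)=W_j(t+s)+W_j(t-s)$ now shows that $W_1(t)f\mapsto W_2(t)f$ preserves inner products. Extend this map by zero on the orthogonal complement, which is invariant. The last assertion follows from $W_j(t)r=r$. ∎

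### 5.2. The support of the kernel

Fix a point of $\Omega_e\cap\partial O$ and take it as the origin. Suppose that $O\supset\{n<0\}$ near zero, where $n$ is smooth, $n(0)=0$ and $dn(0)=e_3$. In Sections 5–7 we assume:

**(L)** *The first medium is nonsingular at zero, and it has no support conormal near $(0,e_3)$ over points near zero.*

The media agree at zero by continuity. Denote their common inadmissible cone there by $\mathcal B$. Let $\mathcal K$ be the support, in the variables $(t,y,x)$, of the distribution kernel of $UW_1(t)$. Let $\mathcal K_0$ be the support of the kernel of $U$. By finite speed,

$$(t,y,x)\in\mathcal K\ \Longrightarrow\ (y',x)\in\mathcal K_0\ \text{ for some }y'\text{ with }|y-y'|\le C|t|. \tag{5.1}$$

If $(y,x)\in\mathcal K_0$ and one of the two points lies in $O$, then $y=x$.

**Lemma 5.2.** *There is a ball $B_0$ about zero such that $U$ is isometric on $L^2(B_0)$, $U^*r=r$ on $B_0$ for every rigid motion, and*

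$$|y-x|\le C\max(n(x),0)\qquad\text{for }(y,x)\in\mathcal K_0,\ x\in B_0. \tag{5.2}$$

*Proof.* There is $\kappa>0$ with the following property, for $a$ near zero and $R$ small. Suppose a solution for the first medium in $\{t^2+|x-a|^2\le R^2\}$ vanishes where $n<0$, and $n(a)\le\kappa R$. Then it vanishes near $(0,a)$. Otherwise $n(x)+2\kappa(t^2+|x-a|^2)/R$ has an interior minimum on its support. Up to sign, its differential there is close to $(0,e_3)$, contrary to (L).

If $g\in D(L_1)$ is orthogonal to the initial space of $U$, then $W_1(t)g=0$ on $O$. Hence $g=0$ on a fixed ball $B_0$. So $L^2(B_0)$ lies in the initial space, and Lemma 5.1 gives the first two assertions.

For a test field $g$, we have $W_1(t)U^*g=W_2(t)g$ on $O$. If $g$ vanishes on $B(a,CR)$, finite speed and the property above give $U^*g=0$ near $a$ whenever $n(a)\le\kappa R$. This is (5.2). ∎

Let $\mathcal B_j(x)$ be the inadmissible cone of the $j$th medium.

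**Lemma 5.3.** *Let $\Psi$ be a $C^2$ function, and let $x,y$ be near zero.*

1. *At a local maximum of $\Psi$ on $\mathcal K$, we have $(\Psi_t,\Psi_y)\in\mathcal B_2(y)$ and $(\Psi_t,\Psi_x)\in\mathcal B_1(x)$.*
2. *At a local maximum of $\Psi(y,x)$ on $\mathcal K_0$, there is $\sigma$ with $(\sigma,\Psi_y)\in\mathcal B_2(y)$ and $(\sigma,\Psi_x)\in\mathcal B_1(x)$.*

*Proof.* (1) Let the maximum be at $(X_0,x_0)$, where $X=(t,y)$. For small $\epsilon$ there is a test field $f$ supported in $B(x_0,\epsilon)$ such that $u=W_2(t)Uf$ is not zero on $B(X_0,\epsilon)$. On $\operatorname{supp}u$ near $X_0$ we have $\Psi(X,x_0)\le\Psi(X_0,x_0)+C\epsilon$. Thus $\Psi(X,x_0)-|X-X_0|^2$ has a local maximum on $\operatorname{supp}u$ within $O(\sqrt\epsilon)$ of $X_0$. Apply Theorem 4.1 and let $\epsilon\to0$. The other inclusion follows in the same way from $W_1(t)U^*g$.

(2) Let the maximum be $\Psi_0$, attained at $(y_0,x_0)$. By (5.1), $\Psi\le\Psi_0+C|t|$ on $\mathcal K$ nearby. Maximize $\Psi-|(y,x)-(y_0,x_0)|^2-t^2/\epsilon$ there. The maximizers satisfy $|t|\le C\epsilon$ and tend to $(0,y_0,x_0)$. Their time slopes are bounded, so (1) passes to the limit. ∎

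## 6. Blow-up of the support

This section improves (5.2) by excluding the matching of different modes.

**Proposition 6.1.** *On $\mathcal K_0$ we have $|y-x|=o(n(x))$ as $x\to0$ with $n(x)>0$.*

Let $\Sigma\subset\mathbb R\times\mathbb R^3$ be the set of limits of $(t_k,y_k-x_k)/n(x_k)$, where $(t_k,y_k,x_k)\in\mathcal K$, $x_k\to0$ and $n(x_k)>0$. It is closed and even in $t$. By (5.1) and (5.2), $|w|\le C(1+|t|)$ for $(t,w)\in\Sigma$. The slice $\Sigma_0=\{w:(0,w)\in\Sigma\}$ is the corresponding limit set of $\mathcal K_0$. It lies in $\{w_3\ge-1\}$, because $n(y)\ge0$ for pairs off the diagonal. We must show that $\Sigma_0\subset\{0\}$.

**Lemma 6.2.** *If a $C^2$ function $\Phi$ has a local maximum on $\Sigma$ at $(t,w)$, with $d\Phi=(-\sigma,\eta)$, then*

$$(\sigma,\eta)\in\mathcal B,\qquad \big(\sigma,\ \eta+(\eta\cdot w-\sigma t)e_3\big)\in\mathcal B .$$

*Proof.* We may assume the maximum is strict. Take a sequence defining $(t,w)$, and put $r_k=n(x_k)$. Maximize

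$$\Phi\big((t',y-x)/n(x)\big)-|x-x_k|^2/r_k^2$$

over the points $(t',y,x)\in\mathcal K$ with $|x-x_k|\le r_k/4$ whose rescaled position lies in a small closed ball about $(t,w)$. The maximal values are at least $\Phi(t,w)-o(1)$, and every rescaled limit point lies in $\Sigma$. So the rescaled maximizers converge to $(t,w)$, and $|x-x_k|=o(r_k)$. The differential of the maximized function, multiplied by $r_k$, tends to $(-\sigma,\eta,-\eta-(\eta\cdot w-\sigma t)e_3)$. Apply Lemma 5.3(1). ∎

*Proof of Proposition 6.1.* Choose a unit vector $\eta_\perp\perp e_3$, and put $\eta(s)=\eta_\perp+se_3$. For all but finitely many choices, Lemmas 2.1 and 2.3 give two properties:

- the line $\eta(s)$ contains no acoustic axis;
- only finitely many pairs $(\sigma,s)$ satisfy $(\sigma,\eta(s))\in\mathcal B$ and $F(\sigma,\eta(s))\neq0$.

Call $s$ *good* if it occurs in none of these pairs. The functions $\lambda_a(s)=\lambda_a(\eta(s))$ are analytic and algebraic, and tend to infinity at both ends. They satisfy $\lambda_1<\lambda_2<\lambda_3$. The convex function $\lambda_3$ has a unique minimum point $s_*$. Define

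$$g(s)=\max_{w\in\Sigma_0\cup\{0\}}\eta(s)\cdot w,\qquad h(s)=s+g(s).$$

Then $h$ is convex and nondecreasing. It suffices to prove $g=0$, since the directions $\pm\eta(s)$ so obtained are dense.

*Step 1: two maximum principles.* We have

$$\eta(s)\cdot w\le g(s)+\lambda_3(s)|t|\qquad\text{on }\Sigma. \tag{6.1}$$

Indeed, for good $s$, $\sigma'>\lambda_3(s)$ and $\kappa>0$, Lemma 6.2 shows that the maximum of $\eta(s)\cdot w-\sigma't-\kappa t^2$ on $\Sigma\cap\{t\ge0\}$ occurs at $t=0$. Let $\sigma'\downarrow\lambda_3$ and $\kappa\downarrow0$, and use continuity in $s$.

Next let $s$ be good, $g(s)>0$ and $T,\sigma_0>0$. We claim that

$$\eta(s)\cdot w<g(s)+\sigma_0T\ \text{ for all }(T,w)\in\Sigma
\ \Longrightarrow\ (\lambda_a(s),\eta(h(s)))\in\mathcal B\ \text{ for some }\lambda_a(s)<\sigma_0. \tag{6.2}$$

Maximize $\eta(s)\cdot w-\sigma_0\sqrt{t^2+\epsilon^2}$ on $\Sigma\cap\{|t|\le T\}$. For small $\epsilon$ the maximum has $|t|<T$. The time slope there equals $\pm\lambda_a(s)$ for some $\lambda_a(s)<\sigma_0$, which forces $t=O(\epsilon)$. Hence $\eta(s)\cdot w\to g(s)$, and Lemma 6.2 gives (6.2).

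By (6.1) we may use any $\sigma_0>\lambda_3(s)$. Since $|\sigma|\le C|p|$ on $\mathcal B$, it follows that $h(s)\to-\infty$ as $s\to-\infty$. Thus $h$ is an increasing homeomorphism of $\mathbb R$.

*Step 2: the fastest front is not displaced.* Let $I=[s_-,s_+]$ with $h(s_-)<s_*$. Choose $\kappa>0$, and then $T$, so that $(\lambda_3-\lambda_2)^2/4\kappa$ and $\kappa T^2$ both exceed $\max_Ig$ on $I$. Set

$$m(s)=\max_{(t,w)\in\Sigma,\ t\ge0}\big[\eta(s)\cdot w-\lambda_3(s)t-\kappa(t-T)^2\big].$$

This function is continuous, and $m\le g$. Suppose that $s$ is good and $m(s)>0$. By (6.1), a maximizer has $\kappa(t-T)^2<g(s)$. So $t>0$, and the slope $\lambda_3+2\kappa(t-T)$ differs from $\lambda_3$ by less than $\lambda_3-\lambda_2$. Lemma 6.2 forces $t=T$ and $(\lambda_3(s),\eta(s+m(s)))\in\mathcal B$. Outside a finite set of $s$ this covector is characteristic. By continuity, throughout $\{m>0\}$,

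$$\lambda_3(s)=\lambda_b(s+m(s))\quad\text{for some }b. \tag{6.3}$$

At $s_-$ this is impossible, because $\lambda_b\le\lambda_3$ and $\lambda_3$ decreases strictly on $[s_-,h(s_-)]$. Hence $m(s_-)\le0$. If $m$ is positive somewhere, let $\alpha=\inf\{m>0\}$. There are $s_k\downarrow\alpha$ with $0<m(s_k)\to0$. For large $k$, (6.3) has $b=3$, so $s_k<s_*<s_k+m(s_k)$. This gives $\alpha<s_*\le\alpha$, a contradiction.

Thus $\eta(s)\cdot w\le\lambda_3(s)T$ for $(T,w)\in\Sigma$ and $s\in I$. We may now apply (6.2) with $\sigma_0$ slightly below $\lambda_3(s)$. The interval $I$ can be arbitrarily large. Using continuity at the finitely many excluded points, we obtain on $\{g>0\}$

$$\lambda_a(s)=\lambda_b(h(s))\quad\text{for some }a\in\{1,2\},\ b\in\{1,2,3\}. \tag{6.4}$$

*Step 3: the two slower modes.* Suppose $J=(\alpha,\beta)$ is a component of $\{g>0\}$. If $\beta<\infty$, then $s<h(s)<\beta$ on $J$, and (6.4) has $a=b$ near $\beta$. This contradicts the strict monotonicity of $\lambda_a$ on a left neighborhood of $\beta$. So $\beta=\infty$.

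For large $s$ all the $\lambda_b$ increase, and (6.4) forces $(a,b)=(2,1)$. The set

$$J_{21}=\{s\in J:\lambda_2(s)=\lambda_1(h(s))\}$$

is therefore nonempty and closed in $J$. On it, $\lambda_1(s)<\lambda_2(s)<\lambda_2(h(s))$, so no other pair in (6.4) occurs. The other pairs also define closed sets, and hence $J_{21}=J$.

If $\alpha$ is finite, we get $\lambda_2(\alpha)=\lambda_1(\alpha)$. If $\alpha=-\infty$, choose $s$ with $h(s)$ minimizing $\lambda_1$, so that $\lambda_2(s)=\min\lambda_1$. Both are impossible. Hence $g=0$. ∎

## 7. The quadratic estimate and local rigidity

Let $\delta=C_2/\rho_2-C_1/\rho_1$. It is Lipschitz on $\Omega_e$, smooth on $\overline\Omega$, and zero on $O$. We prove two opposite estimates between $\delta$ and the width of $\mathcal K_0$.

### 7.1. Moments of the kernel

**Lemma 7.1.** *Let $x_1$ be near zero, and let $\ell,\epsilon>0$ be small. Suppose that $|\delta(x)|\le\epsilon$ and $|y-x|\le\epsilon\ell$ whenever $|x-x_1|\le C\ell$ and $(y,x)\in\mathcal K_0$. Then*

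$$|\delta(x_1)|\le C(\epsilon^2+\ell^4).$$

*Proof.* We may assume $x_1\in\overline\Omega$. Choose a ball of radius $4\ell$ in $\Omega$ within distance $O(\ell)$ of $x_1$. Rescale it to $B(0,4)$, and multiply $L_j$ by $\ell^2$. The coefficients then have uniform smooth bounds. On $B(0,3)$ define

$$b_{jk}=U^*(y_je_k)-x_je_k,\qquad \mathcal Mg=\sum_{j,k}b_{jk}\,\partial_jg_k .$$

Since $U^*$ fixes rigid motions, $b_{jk}=b_{kj}$.

On a cube of side $\epsilon$, the field $U^*g$ depends only on $g$ in the concentric cube of side $3\epsilon$. Expand $g$ about the center and use that $U^*$ is bounded and fixes constants. Summing over the cubes gives

$$\|b\|_{L^2}\le C\epsilon,\qquad \|U^*g-g-\mathcal Mg\|_{L^2(B(0,3))}\le C\epsilon^2\|g\|_{C^2}. \tag{7.1}$$

Call a distribution on $B(0,2)$ *negligible* if its pairing with each test function $\theta$ is at most $C\epsilon^2\|\theta\|_{C^m}$, with uniform $C$ and $m$. This class is preserved by derivatives and by uniformly smooth multipliers. For $g\in C_c^\infty(B(0,4))$ we have $L_1U^*g=U^*L_2g$. By (7.1),

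$$(L_1-L_2)g+L_1\mathcal Mg-\mathcal ML_2g \tag{7.2}$$

is negligible. This is a differential operator in $g$ with distribution coefficients. Taking $g$ equal to monomials of increasing degree on $B(0,3)$ shows that every coefficient is negligible.

The third-order coefficient is $A_1(\xi)\beta(\xi)-\beta(\xi)A_2(\xi)$, where $\beta(\xi)v=\sum b_{jk}\xi_jv_k$. The product $(A_2-A_1)\beta$ is $O(\epsilon^2)$ in $L^2$. Hence $[A_1,\beta]$ is negligible. By Lemma 2.1(3), the map $b\mapsto[A_1,\beta]$ is injective on symmetric $b$, so it has a smooth left inverse near the origin. Thus $b$ is negligible. Now (7.2) shows that $A_1-A_2$, and therefore $\delta$, is negligible.

Finally, test $\delta$ against a function in $C_c^\infty(B(0,2))$, with uniform bounds, that reproduces the values at $x_1$ of all cubic polynomials. Taylor's formula contributes the error $O(\ell^4)$. ∎

### 7.2. A barrier for the width

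Put $q=n+|x|^2$ and $R_z=\{x\in B_0:n(x)\ge0,\ q(x)\le z\}$. Define

$$d(z)=\max_{R_z}|\delta|,\qquad w(z)=\max\{|y-x|:(y,x)\in\mathcal K_0,\ x\in R_z\}.$$

**Lemma 7.2.** *If $z$ and $W$ are small and $w(z)\le W$, then*

$$w(z-CW)\le Cz\,(d(z)+W).$$

*Proof.* Choose a basis of covectors satisfying Lemma 2.4 and $\partial_3\lambda_a\ne0$ for all $a$. Let $\eta$ be one of them or its negative. Fix a small $\epsilon_1>0$ and put $\gamma=C_0(d(z)+W)$. Choose a smooth function $\beta$ such that

$$\gamma\le\beta'\le\epsilon_1,\qquad \beta(q)=\gamma q\ \text{ for }q\le z-CW,\qquad \beta(z)>|\eta|W .$$

Suppose $\eta\cdot(y-x)-\beta(q(x))$ has a positive maximum on $\mathcal K_0\cap\{x\in R_z\}$. There $q(x)<z$, and $n(x)>0$ by (5.2). Lemmas 5.3(2) and 2.4, together with the separation of the three sheets, give

$$\lambda^{(2)}_a(y,\eta)=\lambda^{(1)}_a(x,\eta+\beta'\,dq)$$

for some $a$. Since $dq$ is close to $e_3$, this implies $c\beta'\le C(|y-x|+|\delta(x)|)$. That is false for $C_0$ large. Hence $\eta\cdot(y-x)\le\gamma z$ for $x\in R_{z-CW}$. The six choices of $\eta$ give the estimate. ∎

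### 7.3. Local rigidity

**Proposition 7.3.** *Under (L), the two media agree near zero.*

*Proof.* By Proposition 6.1, $d(z_0)\le\epsilon_0$ and $w(z_0)\le z_0\epsilon_0$, where $\epsilon_0\to0$ as $z_0\to0$. Suppose that for some $z\le z_0$ and $\epsilon\le\epsilon_0$,

$$d(z)\le\epsilon,\qquad w(z)\le z_0\epsilon. \tag{7.3}$$

Apply Lemma 7.1 with $\ell=z_0\epsilon^{1/3}$ and with $\epsilon^{2/3}$ in place of $\epsilon$. It gives $d(z-C\ell)\le C\epsilon^{4/3}$. Lemma 7.2 then gives

$$w(z-C'\ell)\le Cz_0(\epsilon^{4/3}+z_0\epsilon).$$

For small $z_0$, (7.3) therefore holds with $z-C'z_0\epsilon^{1/3}$ and $\epsilon/2$. On iteration, the total decrease of $z$ is $O(z_0\epsilon_0^{1/3})<z_0/2$. Hence $d(z_0/2)=w(z_0/2)=0$.

So $C_1/\rho_1=C_2/\rho_2$ near zero. The expansion (7.1) now holds there with arbitrarily small $\epsilon$, and gives $U^*g=g$ near zero. For $f$ supported there, this means $Uf=(\rho_1/\rho_2)f$. Since $U$ is isometric on these fields, $\rho_1=\rho_2$. ∎

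## 8. Completion of the proofs

*Proof of Theorem 1.1.* The set $\Omega_e\setminus Z$ is connected. If it is not contained in $O$, it contains a point of $\partial O$. Choose a point of $O$ close to that point, and take the largest ball in $O$ centered there. The ball touches $\partial O$ at a point $x_0\in\Omega_e\setminus Z$.

The unique continuation property gives (L) at $x_0$, with $n$ the signed distance to the ball. By Proposition 7.3 the media agree near $x_0$, so $x_0\in O$. This is a contradiction. Thus they agree on $\Omega\setminus Z$, and by continuity on $\overline\Omega$. ∎

*Proof of Theorem 1.3.* Attach the cap where the media are known to coincide. Since $x_0\notin O$, Proposition 7.3 shows that (L) fails at $x_0$. So there are support conormals $(\sigma_k,p_k)\to(0,\nu)$ over points $x_k\to x_0$. They are inadmissible by Theorem 4.1, and Lemma 2.5 gives $\sigma_k=0$ for large $k$. Inadmissibility is closed, so $\nu$ is not Stroh-simple. ∎

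*Proof of Corollary 1.4.* By openness and compactness, there is $\varepsilon>0$ such that every ball of radius $\varepsilon$ in $\Omega$ has a direction $\nu$ that is Stroh-simple at all its points. Suppose a nonzero perturbation supported in such a ball leaves $\Lambda$ unchanged. Then $\Omega\setminus O$ is a nonempty compact subset of the ball. A minimum point of $x\cdot\nu$ on this set contradicts Theorem 1.3. ∎

## References

1. M. I. Belishev, Boundary control in reconstruction of manifolds and metrics (the BC method), *Inverse Problems* 13 (1997), R1–R45.
2. C. I. Cârstea, A. Feizmohammadi, K. Krupchyk and G. Uhlmann, The anisotropic Calderón problem and its linearizations from local boundary measurements, arXiv:2612.32591.
3. C. I. Cârstea, G. Nakamura and L. Oksanen, Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain, arXiv:1903.01178.
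4. M. V. de Hoop, G. Nakamura and J. Zhai, Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map, arXiv:1803.01091.
5. M. V. de Hoop, G. Uhlmann and A. Vasy, Recovery of material parameters in transversely isotropic media, arXiv:1902.09394.
6. H. Diao and U. Durdiev, Unique determination of the Lamé parameters in three dimensions, arXiv:2610.14741.
7. H. Diao, Y. Dong, U. Durdiev and W. Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.
8. M. V. de Hoop, M. Lassas, J. Lu and L. Oksanen, Quantitative unique continuation for the elasticity system with application to the kinematic inverse rupture problem, arXiv:2203.13690.
9. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
10. L. Hörmander, On the uniqueness of the Cauchy problem under partial analyticity assumptions, in *Geometrical Optics and Related Topics*, Birkhäuser, 1997, 179–219.
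11. J. Ilmavirta, M. Salo, H. Schlüter and D. Windisch, Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map, arXiv:2611.04856.
12. M. Lassas, S. Ma, L. Oksanen, M. Salo and J. Zhai, Determination of an anisotropic perturbation in elastic inverse scattering, arXiv:2604.27390.
13. OpenAI, Smooth anisotropic uniqueness in the Calderón problem from one boundary patch, preprint, 2026.
14. OpenAI, Global uniqueness for the smooth isotropic elasticity inverse problem, preprint, 2026.
15. A. Pliś, A smooth linear elliptic differential equation without any solution in a sphere, *Comm. Pure Appl. Math.* 14 (1961), 599–617.
16. L. Robbiano and C. Zuily, Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients, *Invent. Math.* 131 (1998), 493–539.
17. P. Stefanov, G. Uhlmann and A. Vasy, Local recovery of the compressional and shear speeds from the hyperbolic DN map, arXiv:1702.08141.
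18. D. Tataru, Unique continuation for operators with partially analytic coefficients, *J. Math. Pures Appl.* 78 (1999), 505–521.
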